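\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{que}{Question}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\ii}{{\rm i}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\bx}{\hfill$\Box$\medskip}
\begin{document}
\title{\bf Concentration of Energy for the Defocusing NLS in $\R^3$ with a Class of Supercritical Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We consider the defocusing equation
$$\ii u_t+\tfrac12\Delta u=|u|^{2\kappa}u,\qquad x\in\R^3 .$$
For every sufficiently large integer $\kappa$ and every $\varepsilon>0$ we construct a solution with Schwartz data which, in finite time, concentrates at least the fraction $1-\varepsilon$ of its energy at one point. The solution has no continuous extension in $H^1$, and it extends to a global weak solution whose energy drops by that fraction. Its norm blows up in all the $\alpha$-modulation spaces in which small data are known to be global.

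\medskip\noindent{\bf Key words.} NLS, energy-supercritical blowup, loss of energy, four-wave resonance, $\alpha$-modulation space.

\section{Introduction}

This paper is about large solutions of the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
\ii u_t+\tfrac12\Delta u=F(u):=|u|^{2\kappa}u,\qquad u(0)=u_0,
\end{equation}
where $x\in\R^3$ and $\kappa\in\mathbb N$. Smooth solutions preserve $\|u\|_2$ and the energy
$$E(u)=\int e(u)\,dx,\qquad e(u)=\tfrac12|\nabla u|^2+\tfrac1{\kappa+1}|u|^{2\kappa+2}.$$
The scaling-critical Sobolev index is $s(\kappa)=3/2-1/\kappa$. For $\kappa\le2$ all $H^1$ solutions are global \cite{GV,CKSTT1}. For $\kappa\ge3$ the equation is energy-supercritical. Small data still give global solutions, even in spaces not contained in $H^{s(\kappa)}$. Put
$$\|f\|_{M^{s,\alpha}_{2,1}}=\sum_{k\in\mathbb Z^3}\langle k\rangle^{\frac s{1-\alpha}}\|\widehat f\|_{L^2(Q_k)},\qquad Q_k=\langle k\rangle^{\frac\alpha{1-\alpha}}(k+[-C,C]^3).$$

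\begin{thm}[Han and Wang \cite{HW}]
Let $0\le\alpha<1$ and $s>s_\kappa:=3\alpha/2-\alpha/\kappa$. Small data in $M^{s,\alpha}_{2,1}$ give global solutions of \eqref{NLS}, and these scatter.
\end{thm}

Bourgain \cite{Bo} raised the problem of global regularity for large data. Tao \cite{Ta2} obtained blowup for defocusing systems. For the scalar equation, blowup was proved by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for certain powers in dimensions $d\ge5$; see also \cite{CGSS,OA}. Recently Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} reached $d=3$, with $\kappa=13$. In these scalar examples the singularity is a self-similar core whose energy tends to zero. In \cite{BCGS}, for instance, that energy is of order $(T-t)^{s(\kappa)-1}$.

On the other hand, every $u_0\in H^1\cap L^{2\kappa+2}$ has a global weak solution, weakly continuous in this space, with $E(u(t))\le E(u_0)$; cf. Ginibre and Velo \cite{GV}. The known singularities do not decide whether the inequality can become strict.

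\begin{que}
Can a smooth solution of \eqref{NLS} send a positive part of its energy to infinite frequency in finite time?
\end{que}

For the cubic equation on $\mathbb T^2$, transfer to large finite frequencies was obtained in \cite{CKSTT2}, and unbounded growth in infinite time in \cite{Ch}. We show that on $\R^3$ nearly all the energy can be lost in finite time.

\begin{thm}\label{main}
There is $\kappa_0$ with the following property. For every integer $\kappa\ge\kappa_0$ and every $\varepsilon>0$ there exist $T<\infty$, a nonzero solution $u\in C([0,T),\mathscr S(\R^3))$ of \eqref{NLS} and $u_*\in H^1\cap L^{2\kappa+2}$ such that, as $t\to T$, $u(t)\to u_*$ in $L^2$ and in $C^\infty(\R^3\setminus\{0\})$, and
$$e(u(t))\,dx\rightharpoonup e(u_*)\,dx+\mathcal E\delta_0,\qquad \mathcal E\ge(1-\varepsilon)E(u_0).$$
In particular $E(u_*)\le\varepsilon E(u_0)$.
\end{thm}

\begin{cor}\label{cor}
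For $\varepsilon<1$ this solution has no extension in $C([0,T],H^1)$. It extends to a global weak solution with $E(u(t))\le\varepsilon E(u_0)$ for all $t\ge T$. Moreover $\|u(t)\|_{M^{s,\alpha}_{2,1}}\to\infty$ as $t\to T$, for all $0\le\alpha<1$ and $s\ge s_\kappa$.
\end{cor}

We have not computed $\kappa_0$. The solutions are not radial, and we make no claim about their stability.

The energy is carried by wave packets of height at most one, which are essentially linear. Two such packets interact only while they cross a thin layer of higher amplitude, called a plate. There they can be converted almost completely into two other packets. We use these collisions to cut a packet in two, to steer the halves around, and to merge them into one packet with half the mass and $\sqrt2$ times the speed. The plates are produced by earlier stages of the same process. This gives a solution up to a force which vanishes to infinite order at the blowup time. It is very unstable, and we remove the force by a feedback which is carried by tiny fast pulses in the initial data.

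Several ideas come from earlier work. Resonant rectangles and the solution \eqref{slider} are from Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT2}. Multiphase expansions are as in \cite{CDS}. Blowup by a self-reproducing mechanism was proposed by Tao \cite{Ta1}, and cascades grown from very small seeds appear in C\'ordoba and Mart\'{\i}nez-Zoroa \cite{CM}. Control by averaged fast oscillations goes back to Agrachev and Sarychev \cite{AS,Sa}.

We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. The letter $c$ is a small positive constant. Until Section \ref{final} time is negative and the singular point is $(t,x)=(0,0)$. The variables $(x_1,x_2)$ are called horizontal.

Section \ref{spaces} contains the asymptotic calculus. In Section \ref{network} we construct the rays and collisions, and in Section \ref{multi} the approximate solution. The force is removed in Section \ref{force}. The last section proves Theorem \ref{main} and Corollary \ref{cor}.

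\section{Function spaces}\label{spaces}

\subsection{Scales}

We fix a small $\eta>0$ and then a large $\kappa$. Generation $n\gg1$ has the scales
\begin{gather*}
N=2^{n/2},\quad A=N^\eta,\quad R=N^{2/\kappa},\quad L=N^{-2/3}A^{2/5},\quad Z=LA^{-6/5},\\
X=LA^{1/2},\quad \tau=X/N,\quad V=N/A,\quad H=LA^{-4/5},\quad \ell=LA^{-5}.
\end{gather*}
A main packet has speed $\sim N$ and size $L\times L\times Z$, and $L^2Z=N^{-2}$. It travels a distance $\sim X$ in a time $\sim\tau$, at heights $O(H)$. A plate has speed $\sim V$, thickness $\sim\ell$ and density at most $R$.

The exponents $C$ in $A^C$ and $R^C$ below are absolute. We choose $\eta$, and then $\kappa$, so that $A^C\le N^{1/20}$ and $R^C\le A^{1/100}$. Thus
\begin{equation}\label{small}
A^C/(NL)+A^C\tau/L^2\le N^{-1/4}.
\end{equation}

\subsection{Asymptotic classes}

We work with families of functions indexed by $n$ and by further parameters. We write $f=\cO(M)$ if
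$$|D^\alpha f|\le C_{\alpha,\epsilon}N^\epsilon M\qquad\text{for all }\alpha,\ \epsilon>0\text{ and large }n,$$
uniformly in the parameters. Powers of $n$ are invisible in this notation. For the packets of \S\ref{beams} and \S\ref{supply} we take, respectively,
\begin{equation}\label{D}
D=\frac LA\big(N^{-1}\partial_t,\partial_1,\partial_2,A^{-1}\partial_3\big),\qquad D=\ell A^{1/4}\big(N^{-1}\partial_t,\nabla\big).
\end{equation}
In a plate the transversal coordinate is replaced by the variable $s$ of \eqref{cross}, and its derivative by $R^{-1}\partial_s$. For a plate in free flight we differentiate in the ray labels, scaled to unit range. A family is {\it negligible} if it is $\cO(N^{-M})$ for all $M$.

\begin{lem}\label{fix}
Modulo negligible families, a map of a closed set of families into itself which turns differences $\cO(N^{-r})$ into differences $\cO(N^{-r-c})$, for all $r$, has a unique fixed point.
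\end{lem}
\pf Here ``closed'' refers to the ultrametric given by the orders $r$. Sum the increments of the iteration, keeping the $j$th only for $n\ge n_j$. If $n_j$ grows fast enough, the sum differs from the $j$th iterate by $\cO(N^{-r_j})$, with $r_j\to\infty$. The $n_j$ depend only on the constants in the estimates. \bx

We shall solve the slightly modified equation
\begin{equation}\label{mod}
\ii v_t+\tfrac12\Delta v=F(v)+b(t)G(v),\qquad G(v)=\kappa|v|^{2\kappa-2}v,
\end{equation}
where $0\le b\le1$ is a step function. All estimates will be uniform in $b$.

\begin{lem}\label{flat}
Let $U$ be defined for $-N^{-C}\le t\le0$, with $\|U\|_{H^k}\lesssim_kN^{C(1+k)}$. Assume that it solves \eqref{mod}, for some such $b$, with an error negligible in every $H^k$. After a negligible change, the error is $O(N^{-M}|t|^M)$ in $H^k$ for all $k,M$. The change vanishes for $|t|\ge N^{-C'}$, where $C'$ is as large as we wish. At time $t$ it is supported in $\bigcup_{t'\ge t}{\rm supp}\,U(t')$.
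\end{lem}
\pf Write the equation for the correction $d$ as an integral equation from $t=0$, with the Laplacian on the right side. Its Picard iterates $d_j$, with $d_0=0$, have the stated support. Each $d_{j+1}-d_j$ is a polynomial differential expression containing the original error, integrated at least $j+1$ times. So it is $O(N^{-M}|t|^{j+1})$ for every $M$. Take $d=\sum_j\chi(N^{C'}t/\epsilon_j)(d_{j+1}-d_j)$, with a cutoff $\chi$ and $\epsilon_j\to0$ fast. \bx

\section{Network of Wave Packets}\label{network}

\subsection{Collisions}

A {\it packet} is a solution of $\phi_t+\frac12|\nabla\phi|^2=0$ together with a tube of its rays. Its velocity is $\nabla\phi$. On a part of the tube, the {\it plateau}, the density $|u|^2$ will be nearly constant. All tubes are continued up to $t=0$.

A {\it collision} involves two plane {\it pumps} $\phi_1,\phi_3$, a {\it signal} $\phi_2$, an {\it idler} $\phi_4$ and a {\it plate} $\phi_0$. We require
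\begin{equation}\label{res}
\phi_1+\phi_3=\phi_2+\phi_4 .
\end{equation}
The velocities $v_1,\dots,v_4$ then form a rectangle. The pumps have the same density $\rho\in[1/2,1]$ on their plateaus. The signal and the idler begin on the plate, inside both plateaus. The signal has density at most $(1-n^{-4})\rho$. Except at the stations of \S\ref{supply}, it has this density on its own plateau.

The plate lies in $|s|\le1$, where $s$ is constant along its rays, and
\begin{equation}\label{cross}
(\partial_t+v_j\cdot\nabla)s=\Gamma\,(1+\cO(A^{-1/20})),\qquad j=1,\dots,4,
\end{equation}
with one function $\Gamma>0$. A {\it horizontal} collision has a nearly horizontal plate and $\Gamma\sim V/\ell$. A {\it vertical} collision has a plate nearly normal to $e_2$ and $\Gamma\sim N/\ell$. The density $\rho_0$ of the plate is a smooth bump, scaled so that
\begin{equation}\label{gain}
\int\rho_0^{\kappa-1}\,\Gamma^{-1}ds\sim n^2
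\end{equation}
where the signal begins. Hence $R^{1/2}\le\max\rho_0\le R$. The plates are constructed in \S\ref{supply}.

\subsection{The main beams}\label{beams}

All collisions of this subsection are horizontal. We first describe them in the plane $x_3=0$, which we identify with $\mathbb C$.

In a {\it deflection} by the angle $\theta$, the pumps are a packet of velocity $v$ and a {\it target} at rest. The target is a larger box of the same density. The signal has velocity $v'=ve^{\ii\theta}\cos\theta$ and the idler has velocity $v-v'$.

Generation $n$ begins with a collision $U_n$ at time $-\tau$, at a point within $cX$ of the origin. Its signal, the {\it parent}, moves in the direction $-e_2$ with speed $\sim N$. Its plateau is a box with sides $\sim L,L,Z$. In this box we mark ten boxes, separated by gaps of relative size $n^{-4}$. Eight of them are similar to the whole, with ratio $n^{-2}$. The other two are congruent, and are obtained, up to a relative error $O(n^{-2})$, by halving one side. We halve the side which is largest compared with its nominal length. Since $L^2Z=2^{-n}$, the sides remain $\sim L,L,Z$ in all generations.

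At the times $-\tau+jc\tau$, $1\le j\le10$, the $j$th box is removed from the parent by a deflection of angle $\pm\alpha_n$, where $n^{-2}\le\alpha_n\le2n^{-2}$. The rest of the parent goes on. Each box then undergoes $n^2$ further deflections by equal angles. At each collision its plateau is shrunk by the factor $1-n^{-4}$. We call such a sequence a {\it beam}. The total angles are as follows.

\begin{itemize}
\item For the two large boxes they are $\pm(200\pi+\pi/4)$. These beams end with equal speeds and perpendicular velocities. They are the pumps of $U_{n+1}$, whose idler is at rest.
\item For the small boxes they are $\pm(200\pi+\arctan\gamma_n^{-1})$, four with each sign. Here $\gamma\le\gamma_n\le\gamma+1$ and $\gamma$ is a large constant. These beams end with velocities $a(\pm1,-\gamma_n,0)$, $a\sim N$, at points specified in \S\ref{supply}.
\end{itemize}

Each beam has to make a displacement $\Delta x$ in a time $\Delta t\sim\tau$, with $|\Delta x|\le|v|\Delta t/10$. This is a system of three linear equations for the flight times. The directions $\omega_j$ of its segments have mean close to $0$ and second moment close to $\frac12{\rm Id}$. So there is a solution $n^{-2}\Delta t\,(p+\zeta\cdot\omega_j)$ with $p\approx1$ and $|\zeta|\le1/3$. We may also shift any three consecutive deflection times by amounts $\delta t_l$ with $\sum\delta t_l(v_{l-1}-v_l)=0$, without moving the rest of the beam. We add such shifts, with coefficients $\xi_j\in[-\tau n^{-3},\tau n^{-3}]$.

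Along a beam, the speed, the density and the volume change by factors $1-O(n^{-2})$. At $U_{n+1}$ the speed is multiplied by $\sqrt2$. So the kinetic energies $E_n$ of the parents satisfy
\begin{equation}\label{En}
E_{n+1}=E_n(1+O(n^{-2})),\qquad E_n\to E_\infty>0 .
\end{equation}
Starting from a large $n$, we may assume that all these densities lie in $[1/2,1]$.

We now give each collision a height in $[0,H]$. The ten first deflections lie on the line of the parent, to which we give a slope in $[0,H/X]$. The vertical velocities are then $O(n^CNA^{-13/10})$. The targets will in fact have velocities $O(NA^{-3})$. We restore \eqref{res} by changing the horizontal speed of each signal by $O(NA^{-5/2})$. This moves the packets by only $O(LA^{-2})$.

A horizontal plate will descend with speed $\sim V$ and have slope $O(A^{-11/10})$. So \eqref{cross} holds, and the plate crosses a box in time $O(A^{-1/10}L/N)$. The plateau available to the signal therefore differs from that of the pump by a relative distortion $O(A^{-1/10})$. The factors $1-n^{-4}$ absorb it.

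\subsection{The supply of plates and targets}\label{supply}

The eight small beams feed seven vertical collisions, the {\it supply network} of generation $n$. All its packets have $x_2$-velocity $-a\gamma_n$ and lie near the moving plane
$$\Pi_n:\ x_2=a\gamma_n|t| .$$
We describe their $(x_1,x_3)$-velocities in units of $a$. Let $\varphi$ be a small constant.

There are two branches. In each branch, two pairs $(\pm1,0)$ collide at height zero. They emit signals $(\cos\varphi_1,\sin\varphi_1)$ and $(-\cos\varphi_2,\sin\varphi_2)$, with $\varphi_i\in[\varphi,2\varphi]$. These two signals collide in turn. Seen from the centre of its rectangle, the new signal has the polar angle $\pi/4$ in the first branch and $5\pi/4+20\varphi$ in the second. The two new signals are the pumps of the last collision, the {\it station}. Their mean velocity $w_c=O(\varphi)$ has a negative $x_3$-component. The nominal signal of the station is $w_c+re_1$, where $r\approx1$ is the radius of the rectangle.

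Place the station at a positive height, in such a way that its nominal signal reaches the origin at $t=0$, and trace the pumps backward. The angles and the two intermediate times are free. We fix generic values of them, independent of $n$. Then the seven times are distinct, and rays off the plane $x_3=0$ meet other rays only at the collisions. Also no other ray passes through the origin at $t=0$. We dilate the network to the size $c\lambda_nX$, with $\lambda_n\in[1,2]$.

The four first collisions also receive heights in $[0,H]$, by being moved along their signal rays. We restore \eqref{res} by changing only the $x_1$-velocities of the signals, by $O(n^CNA^{-13/10})$. Label the rays by the values of $(t,x_1,x_3)$ on the plate. A vertical plate will have $x_1$-slope $O(A^{-2})$, so these labels are only translated from one collision to the next, up to errors $o(n^{-C}Z)$ in $x_3$. Hence at each vertical collision both plateaus contain a common box with sides $n^{-C}(L/N,L,Z)$.

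The signals of the stations are the plates and targets of later generations. We call them {\it deliveries}. Generation $n$ receives its horizontal plates from a station $n'\equiv0$, and its vertical plates from a station $n'\equiv1\pmod3$, both with $n'=(1-\eta)n+O(1)$. It receives its targets from a station $n'\equiv2$ with $n'=(1-3\eta)n+O(1)$. Primes denote the scales of generation $n'$.

\medskip\noindent{\it Targets.} Here $N'\sim NA^{-3}$ and $Z'=LA^{4/5+O(\eta)}\gg n^CX$. So all the targets, traced back with the nominal velocity, fit into the plateau of the station. They form a single plane signal. The required densities are available, since the density decreases from $n'$ to $n$ by much more than the relative amount $n^{-2}$.

\medskip\noindent{\it Plates.} Here $N'\sim V$, $L'=LA^{2/3+O(\eta)}\gg n^CX$ and $X'=LA^{7/6+O(\eta)}$. Work in the frame in which the pumps of the station have velocities $\pm w$. For any line $\Lambda$, the phases
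$$\phi_2=-|w|\,{\rm dist}(x,\Lambda)-\tfrac12|w|^2t,\qquad\phi_4=|w|\,{\rm dist}(x,\Lambda)-\tfrac12|w|^2t$$
solve the eikonal equation and satisfy \eqref{res}. Put $J=A^{11/10}$. A plate consists of the rays of $\phi_2$ with labels
$$|t-t^*|\le L_0/N',\qquad|x_1-x_1^*|\le CL,\qquad|s|\le1,\quad s=\pm\frac{x_3-x_3^*}{J\ell}.$$
We take $L_0=CL$ for a horizontal plate and $L_0=LA^{-9/10}$ for a vertical one. The central ray is aimed at the collision which needs the plate, and $x_1^*$ is chosen so that it arrives on time. This takes a shift $O(n^CX)$, which is within the plateau.

The line $\Lambda$ meets the central ray at a right angle, at distance $X'/J\gg L$ beyond the collision. It is normal to $e_3$ for a horizontal plate and to $e_2$ for a vertical one. The flight compresses the packet by a factor $\sim J$ in the direction normal to $\Lambda$ and to the ray. So the plate arrives with thickness $\sim\ell$, and it was emitted with density $O(R/J)$. It would need a further time $X'/(JV)\gg\tau$ to reach $\Lambda$, and the idler diverges. Thus no caustic occurs for $t\le0$.

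It remains to choose $t^*$. For a vertical plate we choose it so that the central ray is normal to $e_2$. The $x_1$-slope of the plate is then $O(L_0/X')=O(A^{-2})$. Different plates, with their idlers, stay in disjoint ranges of $x_2$, because the $x_2$-coordinates of their collisions will differ by much more than $L$.

For horizontal plates we space the $t^*$ by $nL/N'$, in the order in which they are to pass $x_3=0$. The rays then have slope $O(n^CL/X')$, and the plates have slope $O(1/J)$. While near the station, different plates and their idlers are separated in $x_2$. The idlers stay separated in height. The plates do so until each is within $X'/J$ of its own collision, and these collisions will be much farther apart than that.

In all cases the signal varies on lengths at least $J\ell\gg\ell'A^{1/4}$. So it belongs to the class \eqref{D} of generation $n'$.

\subsection{General position}

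The {\it thickened} tube of a packet is its dilate by $N^\epsilon$ about the central ray. For deliveries and their idlers it is instead the tube prolonged by $N^\epsilon Z'$ along the rays, near the station and in the frame used above.

\begin{lem}\label{general}
The free parameters can be chosen so that the following hold for small $\epsilon$ and large $n$.

{\rm(i)} Two thickened tubes meet only if they belong to a common collision, and then only within a time $N^{2\epsilon}L/N$ of it.

{\rm(ii)} In a horizontal collision, let $e,e'$ be the sides of the rectangle issuing from its slow vertex, which is the target or the idler of $U_n$. Then $|v_0\cdot e|$, $|v_0\cdot e'|$ and $|v_0\cdot(e+e')|$ are at least $n^{-C}NV$.
\end{lem}
\pf Choose the positions of the $U_n$, the numbers $\alpha_n,\gamma_n,\lambda_n,\xi_j$, the heights and the slopes independently and uniformly. We show that the probability of failure in generation $n$ is summable, and apply the Borel--Cantelli lemma.

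In (ii), each direction either depends on $\alpha_n$ or $\gamma_n$ at a rate at least $n^{-C}$, or is a multiple of $\pi/4$. The horizontal direction of $v_0$ was fixed in an earlier generation and is not such a multiple. This gives (ii).

{\bf Step 1.} (Horizontal distances.) During a time $O(\tau)$ a delivery to generation $n$ moves by $o(L)$, so we regard it as horizontally at rest. A delivery to a later generation is either at rest in the same sense or far above the height $H$.

Consider two objects. Each is a collision, a tube of \S\ref{beams} or a resting delivery at a given time, a point where a ray of a supply network crosses $x_3=0$, or the point $(0,0)$. Let $X$ be the scale of the earlier one. By varying a $\xi_j$, a point $U_n$, or $\lambda_n,\gamma_n$, we can displace one object at a rate $n^{-C}X$ and keep the other fixed. Hence
\begin{equation}\label{spread}
\mathbb P(\text{horizontal distance}\le\delta X)\le n^C\delta .
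\end{equation}
The exceptions are objects with a common collision, objects within three steps on one beam, and objects of one supply network. For them the conclusions below follow from the construction: a beam is locally a convex polygon, and the velocities at neighbouring collisions differ by at least $n^{-C}N$, except for those at rest.

Take $\delta=A^{-1/100}$. We may then assume that each of these tubes stays at distance $\delta X$ from $(0,0)$, from the crossing points, and from all collisions to which it does not belong. The same holds for any two collisions. In particular only $n^C$ pairs have to be considered in each generation. Next apply \eqref{spread} with $\delta=N^\epsilon A^{-1/2}$ at $A^{2/5}$ equally spaced times. We may then assume that two tubes with no common collision overlap horizontally for a time $O(\tau A^{-2/5})$ at most.

{\bf Step 2.} (Heights.) During such an overlap each tube occupies a range of heights of length $O(N^\epsilon LA^{-9/10})$. The height of a tube is a linear function of the heights of its own collisions and their neighbours. By Step 1 the overlap takes place away from these collisions, so the coefficients are at least $A^{-1/50}$. The two tubes depend on different sets of these variables. Since $H=LA^{-4/5}$, they meet with probability $O(A^{-1/20})$.

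{\bf Step 3.} (The supply networks.) By Step 1, the tubes of a network meet no tube of \S\ref{beams}, except at their own collisions. Everything emitted by a network stays within $N^\epsilon L$ of its plane $\Pi_n$. The speeds of different planes have ratios bounded away from $1$. This leaves three cases.

{\it Case 1.} Two tubes of different networks, neither a delivery. They can meet only near $t=0$. Their endpoints are nonzero and are dilated independently.

{\it Case 2.} A tube of a network and a delivery from another network. They can meet only when the delivery is at rest near its collision. If that collision belongs to the same network as the tube, the plane $\Pi_n$ passes it only at the collision time. Otherwise we can displace the collision off the ray, as in \eqref{spread}.

{\it Case 3.} Two deliveries from different networks. Their vertical speeds have a ratio bounded away from $1$. So they have the same height only once, within $O(X)$ of the origin. We apply the displacement argument of \eqref{spread} at that moment. In the exceptional cases both are then at their collisions.

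Deliveries from one station were separated in \S\ref{supply}. Finally, two tubes with a common collision separate within the stated time, by their relative velocity. \bx

For $\mathbf m\in\mathbb Z^4$ with $\sum m_j=1$, put $\phi_{\mathbf m}=\sum_{j=0}^3m_j\phi_j$ and $\Omega_{\mathbf m}=\partial_t\phi_{\mathbf m}+\frac12|\nabla\phi_{\mathbf m}|^2$.

\begin{lem}\label{nonres}
If $\phi_{\mathbf m}$ is not one of $\phi_0,\dots,\phi_4$, then $|\Omega_{\mathbf m}|\ge N^2A^{-3}$ for $n\ge n(\mathbf m)$.
\end{lem}
\pf For a horizontal collision, subtract the velocity of the slow vertex, which is $o(V)$. The velocity of $\phi_{\mathbf m}$ becomes $je+j'e'+m_0g$, where $|g|\sim V$, and
$$2\Omega_{\mathbf m}=j(j-1)|e|^2+j'(j'-1)|e'|^2+2m_0\,g\cdot(je+j'e')+m_0(m_0-1)|g|^2 .$$
If $(j,j')\notin\{0,1\}^2$, the first two terms dominate. Otherwise $m_0\neq0$. If $(j,j')\ne0$, the third term dominates, by Lemma \ref{general}(ii). If $(j,j')=0$, only the last term is left.

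For a vertical collision the case $m_0=0$ is the same. Let $w_j$ be the $(x_1,x_3)$-velocities in units of $a$. Let $w_c$ and $r$ be the centre and radius of their circle, and put $W=\sum_{j\ge1}m_jw_j$. Since $v_0=o(N)$,
$$2a^{-2}\Omega_{\mathbf m}=\gamma_n^2m_0(m_0-1)+|W|^2-2w_c\cdot W-(1-m_0)(r^2-|w_c|^2)+o(1).$$
For $m_0\ne0,1$ this is positive, because $\gamma$ is large. For $m_0=1$, $W$ is a nonzero vector of the lattice generated by the sides. By construction the sides are longer than $2|w_c|$. \bx

\section{Multi-wave Estimates}\label{multi}

\subsection{The four-wave system}

In a plate the leading equations will be
\begin{equation}\label{ode}
\ii\,\partial_\sigma a_j=\Big(2\sum_{l=1}^4|a_l|^2-|a_j|^2\Big)a_j+2a_{j+1}\bar a_{j+2}a_{j+3},\qquad j\in\mathbb Z/4 .
\end{equation}
For $|p|^2=|q|^2=\rho$ and $w=w_0e^{\sqrt3\rho\sigma}$, a direct calculation gives the solution
\begin{equation}\label{slider}
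(a_1,a_2,a_3,a_4)=\frac{e^{-3\ii\rho\sigma}}{\sqrt{1+|w|^2}}\,\big(p,\ wp,\ q,\ e^{-2\pi\ii/3}\bar wq\big).
\end{equation}
Every value of $a_2(0)$ with $|a_2(0)|^2\le(1-n^{-4})\rho$ is attained by exactly one $w_0$, and $|w_0|\le n^2$. The derivatives of this correspondence and of its inverse are bounded by powers of $n$.

\begin{lem}\label{lin}
Let $S\sim n^2$ and $|w_0|\le2n^2$. Linearize \eqref{ode} at \eqref{slider} on $[-S,0]$, and use the pointwise norm
$$|a_1|+|a_3|+e^{-\sqrt3\rho\sigma}(|a_2|+|a_4|).$$
Given an integrable source, the values of $a_1,a_3$ at $-S$ and the value of $a_2$ at $0$, the linearized system has a solution bounded by $n^C$ times the data. It depends linearly on the data, and its derivatives in the parameters satisfy similar bounds.
\end{lem}
\pf Remove the factor $e^{-3\ii\rho\sigma}$ and multiply $a_2,a_4$ by the weight. For $\sigma\le-C\log n$, the system is an $O(n^{-C'})$ perturbation of a block triangular one, where $C'$ grows with $C$. The block of the pumps is nilpotent. The other block has eigenvalues $0$ and $-2\sqrt3\rho$. So the forward propagator is $O(n^C)$ there. On the remaining interval the same bound follows from Gronwall's inequality.

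Solve forward with $a_2=a_4=0$ at $-S$. Then correct $a_2(0)$ by adding a derivative of \eqref{slider} with respect to $w_0$. This changes $a_1,a_3$ at $-S$ by an exponentially small amount, which is removed by a Neumann series. Derivatives in the parameters solve problems of the same form. \bx

\subsection{The approximate solution}

The collisions occupy a small fraction of the time. So we can choose $T_n\in[-\tau_n,-\tau_n+c\tau_n/2]$ at which all thickened tubes are disjoint. Put $I_n=[T_n,T_{n+1})$.

\begin{prop}\label{approx}
There is a ball $K$ with the following property. Let $b=b_n\in[0,1]$ on $I_n$. Then there is a function $v$, supported in $K$ and continuous in time, such that
$$\ii v_t+\tfrac12\Delta v=F(v)+bG(v)+f$$
and, on $I_n$,
$$|\partial^\alpha_{t,x}v|\le C_\alpha N^{C(1+|\alpha|)},\qquad|\partial_x^\alpha f|\le C_{\alpha,M}N^{-M}.$$
The constants do not depend on $b$. The function $v$ extends continuously to $t=0$ with values in $C^\infty(\R^3\setminus\{0\})$. At time $T_n$ it is a sum of disjointly supported packets. The parents and the deliveries have the densities prescribed in Section \ref{network}, up to small errors.
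\end{prop}
\pf Put $\mathcal T_j=\partial_t+\nabla\phi_j\cdot\nabla+\frac12\Delta\phi_j$. We write a plate as $a_0e^{\ii(\phi_0+\theta)}$, with a real unknown $\theta=\cO(A^C)$. Every other packet is written as $a_je^{\ii\phi_j}$.

{\bf Step 1.} (Deliveries.) We prescribe each delivery exactly at the middle of its flight, where its density is at most $1$. From then until its collision it meets nothing. For a plate the equations are
$$(\partial_t+\nabla\phi_0\cdot\nabla)\theta=-|a_0|^{2\kappa}-\kappa b|a_0|^{2\kappa-2},\qquad\mathcal T_0a_0=\tfrac\ii2e^{-\ii\theta}\Delta(a_0e^{\ii\theta}).$$
By \eqref{small} the last term has a time integral $\cO(N^{-1/4})$, also as a Lipschitz constant. Lemma \ref{fix} solves this system, and the simpler one for a target. In the first half of its flight a delivery is treated as an ordinary signal and solved backward.

{\bf Step 2.} (Elimination of harmonics.) Near a collision we add terms $U_{\mathbf m}e^{\ii(\phi_{\mathbf m}+m_0\theta)}$ for the other $\mathbf m$. The equation for $U_{\mathbf m}$ consists of $\Omega_{\mathbf m}U_{\mathbf m}$ and of transport, diffraction and nonlinear terms. These other terms have size and Lipschitz constant $\cO(A^CN/L)$, since $\rho_0^\kappa\lesssim Rn^2\Gamma$. By Lemma \ref{nonres} and \eqref{small}, Lemma \ref{fix} determines the $U_{\mathbf m}=\cO(N^{-1/4})$ as local expressions in $a_0,\dots,a_4$ and the derivatives of $\theta$. Only finitely many harmonics occur at each order.

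Let $\mathcal H$ be the average, over the four independent phases, of
$$|v|^{2\kappa+2}/(\kappa+1)+b|v|^{2\kappa},\qquad v=\textstyle\sum_{j=0}^4a_je^{\ii\phi_j}.$$
It depends on $a_0$ only through $\rho_0=|a_0|^2$. What remains of \eqref{mod} is
\begin{equation}\label{red}
\begin{gathered}
(\partial_t+\nabla\phi_0\cdot\nabla)\theta=-\partial\mathcal H/\partial\rho_0,\qquad\mathcal T_0a_0=\mathcal R_0,\\
\mathcal T_ja_j=-\ii\,\partial_{\bar a_j}\big(\mathcal H-\mathcal H|_{\rho_0=0}\big)+\mathcal R_j,\qquad1\le j\le4.
\end{gathered}
\end{equation}
The terms $\mathcal R_j$ contain the harmonics, the diffraction, and the interaction in the absence of the plate, which is $\cO(1)$. Their size and Lipschitz constant are $\cO(A^CN^{-1/3}/\tau)$. Away from the collisions we have the same equations with a single packet.

The construction commutes with constant shifts of the phases. Therefore each monomial of $\mathcal R_0$ contains $a_0$. Each monomial of $\mathcal R_j$ contains either $a_j$ or all three other vertices of the rectangle, possibly conjugated or differentiated.

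{\bf Step 3.} (Crossing a plate.) Regard the $\mathcal R_j$ as given sources. Then $a_0$ is known. The average of $|a_0e^{\ii\phi_0}+w|^{2\kappa+2}$ over $\phi_0$ is $\sum_l\binom{\kappa+1}l^2\rho_0^{\kappa+1-l}|w|^{2l}$. So the nonlinearity in the equation for $a_j$ is the sum of three parts. The first is a real potential common to all $j$. The second is $\beta=\frac12\kappa^2(\kappa+1)\rho_0^{\kappa-1}$ times the right side of \eqref{ode}. The third is $\cO(R^{-1/2}\Gamma)$.

Use $s$ as the evolution variable and remove the common potential by a phase, which is $\cO(R)$. Put
$$\sigma=-\int_s^1\beta\,\Gamma^{-1}ds' .$$
By \eqref{D}, the derivatives tangent to the plate contribute $\cO(A^{-1/4}R^C)$. By \eqref{cross}, the differences between the four crossing speeds contribute $\cO(A^{-1/20}R^C)$. Thus we obtain \eqref{ode} up to terms of size and Lipschitz constant $\cO(R^{-1/2})$. In the equations for $a_2,a_4$, each of these terms contains $a_2$ or $a_4$.

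Prescribe $a_1,a_3$ at $s=-1$. Prescribe $a_2$ at $s=1$, supported in both plateaus and of the size allowed in Section \ref{network}, up to a small error. On the plateaus we perturb \eqref{slider}, using Lemmas \ref{lin} and \ref{fix}. Off the support of the prescribed value and of the sources for $a_2,a_4$, we have $a_2=a_4=0$, and the plate only changes the phases of the pumps. The solution is Lipschitz in the data and sources, with constant $\cO(R^C)$, and
\begin{equation}\label{weight}
a_2,\ a_4=e^{\sqrt3\rho\sigma}\cO(1)\qquad\text{in the plate}.
\end{equation}
By \eqref{gain} they are $O(e^{-cn^2})$, hence negligible, at $s=-1$. We cut them off there. Finally $\theta$ is found by integration. Passing to the coordinates of the plate and back preserves the classes \eqref{D}.

{\bf Step 4.} (The fixed point.) We consider all packets of all generations at once. We require each amplitude to be negligible outside its thickened tube, for every $\epsilon$. In its plate, a signal or idler must satisfy \eqref{weight} and be supported in the plateaus of the pumps.

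Given such a family, compute the $\mathcal R_j$ and solve \eqref{red} with these sources. Outside the plates this is integration along rays. In the plates it is Step 3. At $s=1$ each signal is given its exact profile from Section \ref{network}. For a delivery it is given the value obtained by integrating backward from the middle of the flight.

The support conditions are preserved. Indeed, a source outside the support of $a_j$ needs three vertices of the rectangle to overlap. This lasts a time $N^\epsilon L/N$ at most. In a vertical collision it lasts only $N^\epsilon Z/N$ in each plane parallel to $\Pi_n$, since two of any three vertices have different $x_3$-velocities. At a station, the signal and the idler move along the same lines in opposite directions, and each is generated only where the other is present. So the value required of a delivery is supported within $N^\epsilon Z$ of its nominal support, and hence in the plateaus.

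Every signal leaves its plate with a prescribed value, and no packet crosses more than eleven plates afterward. So the solution depends on the sources through a bounded number of applications of Step 3. By Step 1, a generation depends only on itself, on the preceding one, and, through the backward integration, on later ones. Our map therefore gains a factor $N^{-1/4}$ on differences, and Lemma \ref{fix} applies.

{\bf Step 5.} Cut off the packets to their thickened tubes and add them, together with the harmonics. By Lemma \ref{general} there are no further interactions. The jumps of $b$ occur where the packets are isolated, and there no time derivative was used. The error due to generation $n$ is negligible in terms of $N_n$.

All packets of generation $n$ are isolated for $|t|\le c\tau_n$. Apply Lemma \ref{flat} to each of them, with $C'$ so large that the supports stay disjoint. Their errors become $O(|t|^M)$, uniformly in $n$. This gives the bound on $f$. The bounds on $v$ hold because only generations up to $(1+4\eta)n$ are present during $I_n$. Finally, generation $n$ lies within $O(X_n)$ of the origin, apart from its deliveries in flight. \bx

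\section{Removal of the Force}\label{force}

Only the support and the bounds in Proposition \ref{approx} are used in this section. We also use the local smoothing estimate \cite{CS}
\begin{equation}\label{kato}
\|\chi e^{\ii t\Delta/2}g\|_{L^2([0,1],H^{k+1/2})}\lesssim\|g\|_{H^k},\qquad\chi\in C_c^\infty,
\end{equation}
and its dual.

\begin{prop}\label{shadow}
One can choose $b$ so that, for all large $n_0$, NLS has a solution $u=v+h$ on $[T_{n_0},0)$ with $h\in C([T_{n_0},0],\mathscr S)$. The norm of $h(T_{n_0})$ in $H^1\cap L^\infty$ is $O(N_{n_0}^{-M})$ for every $M$.
\end{prop}
\pf On $I_n$ put $\mu=N^{C_1}$ and $\nu=\mu^{C_2}$, with $1\ll C_1\ll C_2$. Regard a large cube containing $K$ as a torus, and let $P$ be the projection on its frequencies $|k|\le\mu$. Write $G=G(v)$. The linearization of $F$ is
$$F'(v)w=|v|^{2\kappa}w+2G\,{\rm Re}(\bar vw).$$
The second term causes the instability. We shall cancel its low frequencies.

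{\bf Step 1.} (The linear estimate.) Consider
\begin{equation}\label{loop}
\ii w_t+\tfrac12\Delta w=|v|^{2\kappa}w+2G(1-P){\rm Re}(\bar vw)+g .
\end{equation}
Let $\chi=1$ on $K$. Since $1-P$ is an orthogonal projection,
$$\big|\partial_t\|w\|_2^2\big|\le\mu^{-1}N^C\|\chi w\|_{H^{1/2}}^2+2\|g\|_2\|w\|_2 .$$
By \eqref{kato}, $\|\chi w\|_{L^2(I_n,H^{1/2})}\lesssim N^C\sup_{I_n}\|w\|_2+\|g\|_{L^1(I_n,L^2)}$. For large $C_1$ this gives
\begin{equation}\label{L2}
\sup_{I_n}\|w\|_2\le2\|w(T_{n+1})\|_2+C\|g\|_{L^1(I_n,L^2)} .
\end{equation}
If $w(0)=0$, the dual of \eqref{kato} gives, for $t\in I_n$,
\begin{equation}\label{Hk}
\|w(t)\|_{H^k}\lesssim\sum_{m\ge n}N_m^{C_k}\sup_{I_m}\|w\|_{H^{k-1/2}}+\int_t^0\|g\|_{H^k}\,dt' .
\end{equation}

{\bf Step 2.} (The pulses.) Assume $b_n\le\nu^{-3}$. Let $q(t,x)$ be a real trigonometric polynomial of degree $\mu$ on each $I_n$, with
\begin{equation}\label{q}
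|\widehat q_k|\le b_n\mu^{-4},\qquad|\partial_t\widehat q_k|\le b_n\mu^3 .
\end{equation}
We construct $z$, depending continuously on $q$, such that
\begin{equation}\label{z}
\ii z_t+\tfrac12\Delta z=F(v+z)-F(v)-G\,(b-q)+r,\qquad\|r\|_2\le b_n\nu^{-1/5}+\epsilon_n\ \text{ on }I_n .
\end{equation}
Here $\epsilon_n$ is a negligible sequence independent of $b$ and $q$.

Let $Q\sim\mu^3$ be the number of frequencies. Then
$$b-q=Q^{-1}\sum_k\pi_k,\qquad\pi_k=b-Q\,{\rm Re}(\widehat q_ke^{\ii k\cdot x})\in[b/2,2b].$$
Divide $I_n$ into cycles of $Q$ slots of length $\delta\sim\nu^{-1/4}$, one for each $k$. Freeze $q$ at the start of each cycle. To the slot of $k$, with midpoint $t_*$, assign a unit vector $\omega\perp k$. Put
$$\phi=\nu\omega\cdot x-\tfrac12\nu^2t,\qquad a^0=\Big(\frac{\nu\delta\,\pi_k(x)}{\kappa+1}\Big)^{1/2}\psi\big(x-\nu\omega(t-t_*)\big),$$
where $\psi\in C_c^\infty$ and $\int\psi^2(x+y\omega)\,dy=1$ on $K$. Then $a^0$ is constant along the rays of $\phi$, and $(\kappa+1)\int|a^0|^2dt=\delta\pi_k$ on $K$.

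For $|t-t_*|\le C/\nu$ we seek a pulse $\sum_{m\ne0}a_me^{\ii m\phi}$ with
$$-\tfrac12m(m-1)\nu^2a_m+\ii(\partial_t+m\nu\omega\cdot\nabla)a_m+\tfrac12\Delta a_m=F_m,\qquad m\ne0,$$
where $F_m$ is the $m$th harmonic of $F(v+\text{pulse})$. We integrate along the rays for $m=1$ and divide for $m\neq1$. Each iteration gains $\mu^2/\nu$, so Lemma \ref{fix} applies. The solution differs from $a^0e^{\ii\phi}$ by a relative error $O(\mu^C/\nu)$. The harmonic $m=0$ is left over. Since $\partial\bar\partial F=(\kappa+1)G$,
$$F_0=F(v)+(\kappa+1)|a^0|^2G+O(b\mu^C\nu^{-1/4}).$$

Once the pulse is outside $K$, only $a_1$ remains. Continue it in both time directions as an exact small solution of NLS. It is negligible outside the cone
$$|x-\nu\omega(t-t_*)|\le C+\mu^2|t-t_*|,$$
because each commutator with a cutoff adapted to this cone gains $\mu^{-1}$. We cut it off there and apply Lemma \ref{flat}.

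These cones can be made disjoint. Reserve for each pulse two caps of radius $\nu^{-1/2}$ about $\pm\omega$. The sum of all their diameters is $O(\sum_{n\ge n_0}\nu_n^{-1/4})$, which is small. So each new $\omega$ can be chosen on the circle $k^\perp$ outside all the earlier caps.

Let $S$ be the time primitive of $(\kappa+1)\sum|a^0|^2-(b-q_{\rm frozen})$. On $K$ it vanishes at the end of each cycle and is $O(b\mu^C\delta)$, together with two space derivatives. Let $z$ be the sum of all the pulses and of $-\ii GS$. This gives \eqref{z}. All truncations can be chosen independently of $b$ and $q$, so $z$ and $r$ are continuous in $q$.

We now fix $b$. Enlarge $\epsilon_n$ so that it also bounds $\|f\|_2$ for every $b$. Choose $b_n>0$ nonincreasing and negligible, with $b_n\nu_n^{-1/5}\ge\epsilon_n$. Then, uniformly in $q$, $z$ is continuous and small in $\mathscr S$ up to $t=0$, $z$ is negligible on $K$, and $r$ is negligible in $\mathscr S$.

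{\bf Step 3.} (Closing the loop.) By \eqref{z}, the function $u=v+z+w$ solves NLS if $q=2P\,{\rm Re}(\bar vw)$ and $w$ solves \eqref{loop} with
\begin{equation}\label{g}
g=F(v+z+w)-F(v+z)-F'(v)w-f-r .
\end{equation}
Let $\mathcal D$ be the set of all $w$ on $[T_{n_0},0)$ such that, on each $I_n$,
$$\|w\|_2\le b_n\nu_n^{-1/8},\qquad\|w\|_{H^2}\le1,\qquad\|w_t\|_{H^{-2}}\le b_n .$$
It is convex, and compact for locally uniform convergence. Given $w\in\mathcal D$, the function $q$ satisfies \eqref{q}. Define $z$ by Step 2 and $g$ by \eqref{g}.

By interpolation $\|w\|_\infty$ is negligible. Every monomial in the first three terms of \eqref{g} contains $w$ and a further factor $w$ or $z$. Hence, for large $n_0$,
$$\|g\|_2\lesssim b_n\nu_n^{-1/8},\qquad\|g\|_{H^2}\lesssim1 .$$
Solve \eqref{loop} backward from zero data at $T_m$, and let $m\to\infty$. By \eqref{L2} we obtain a solution $\widetilde w$ with $\|\widetilde w\|_2\lesssim|I_n|\,b_n\nu_n^{-1/8}$, and it is the only one with such a bound. By \eqref{Hk} and interpolation, $\|\widetilde w\|_{H^2}\le1$. The equation gives the bound on $\widetilde w_t$. So $w\mapsto\widetilde w$ maps $\mathcal D$ into itself, and it is continuous by uniqueness. The Schauder--Tychonoff theorem gives a fixed point.

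Suppose that $w$ is bounded in $H^k$, $k\ge2$. Then it is negligible in $H^{k-1/4}$. So are all the terms of its equation which contain $v$, and these are supported in $K$. Apart from $f$ and $r$, the only other term is $F(z+w)-F(z)$. The dual of \eqref{kato}, the tame product estimate and Gronwall's inequality show that $w$ is bounded in $H^{k+1/4}$. Thus $w$ is bounded in every $H^k$. It then solves a linear Schr\"odinger equation with bounded smooth coefficients, a source bounded in $\mathscr S$, and $w(0)=0$. Hence $w\in C([T_{n_0},0],\mathscr S)$. Take $h=z+w$. \bx

\section{Proof of Theorem \ref{main}}\label{final}

Take $n_0$ large. Delete from $v$ all packets which take part in no collision after $T_{n_0}$. They meet no other packet, so the bounds of Proposition \ref{approx} still hold for $t\ge T_{n_0}$, with the same constants. Let $u=v+h$ be given by Proposition \ref{shadow}.

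At time $T_{n_0}$ the remaining packets are of three kinds.
\begin{itemize}
\item The parent of generation $n_0$ has energy $E_{n_0}+o(1)$.
\item The supply packets of a bounded number of earlier generations have energy $O(n_0^{-6})$.
\item A target in flight has energy $O(A^{-6})$. A plate in flight has kinetic energy $O(V^2R\ell L^2)=O(A^{-1})$ and potential energy $O(R^2n^2NL^2)=O(N^{-1/4})$. There are $O(n^2)$ of each in a generation.
\end{itemize}
By \eqref{En}, $E(u(T_{n_0}))=E_\infty+o(1)$ as $n_0\to\infty$.

As $t\to0$, $u(t)$ converges in $C^\infty(\R^3\setminus\{0\})$ to a function $u_*$, with uniform rapid decay at infinity. Since the energy is conserved, $u_*\in H^1\cap L^{2\kappa+2}$ and $u(t)\to u_*$ in $L^2$. Moreover $e(u(t))\,dx\rightharpoonup e(u_*)\,dx+\mathcal E\delta_0$, where $\mathcal E=E(u)-E(u_*)$.

At time $T_n$ the parent lies within $O(X_n)$ of the origin and has energy $E_n+o(1)$, while $h$ is bounded in $W^{1,\infty}$. Hence $\mathcal E\ge E_\infty$. For large $n_0$ this is at least $(1-\varepsilon)E(u)$. A translation in time gives Theorem \ref{main}. \bx

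\noindent{\bf Proof of Corollary \ref{cor}.} The energy of the parents is kinetic, up to $o(1)$. So $u(t)$ does not converge in $H^1$. To continue $u$, take a weak solution from \cite{GV} with data $u_*$.

By Bernstein's inequality on each $Q_k$, we have $\|u\|_{3\kappa}\lesssim\|u\|_{M^{s,\alpha}_{2,1}}$ for $s\ge s_\kappa$. By \eqref{gain}, during $I_n$ a plate of generation $n$ has $\rho_0^{\kappa}\gtrsim N^{5/3}$ on a set of volume $\sim\ell L^2$. Therefore
$$\|u(t)\|_{3\kappa}^{3\kappa}\gtrsim N^{5/2}\ell L^2\gtrsim N^{1/4}\to\infty .\eqno\Box$$

\end{document}
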